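\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}

\title[Product sets in $\SU(n)$ and $\SO(n)$]{A sharp Brunn--Minkowski inequality in high dimension and product-free subsets of $\SU(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

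\begin{abstract}
We determine, at exponential scale, how large three subsets of $\SU(n)$ or $\SO(n)$ must be for their product to be the whole group. Namely, let $N$ be the real dimension of the defining representation and let $r_1,r_2,r_3\in(0,\pi/2)$ satisfy $r_1+r_2+r_3>\pi$. We prove that for large $n$,
$$\mu(A_j)\geq(\sin r_j)^N\quad(j=1,2,3)$$
implies that $A_1A_2A_3$ is the whole group. The constant $\pi$ is optimal. It follows that the largest product-free subset of $\SU(n)$ has measure
$$\left(3/4+o(1)\right)^n,$$
so that the example of Gowers has the right exponential rate.

Our approach uses, in growing dimension, three tools with counterparts in Machado's work on Brunn--Minkowski stability: double counting along a subgroup, density functions and local quasi-randomness. We combine them with a transport argument and a Gaussian density increment.
\end{abstract}
\maketitle

\section{Introduction}

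The Brunn--Minkowski problem in a compact group $G$, with Haar probability measure $\mu$, asks how small the product $AB:=\{ab:a\in A,b\in B\}$ can be in terms of $\mu(A)$ and $\mu(B)$. When $G$ is connected, Kemperman \cite{Kem} proved that $\mu(AB)\geq\min(1,\mu(A)+\mu(B))$. Much more is true in simple Lie groups. For a fixed group and sets of measure tending to $0$, the asymptotically sharp inequality was found by Jing, Tran and Zhang \cite{JTZ} in $\SO(3)$ and by Machado \cite{Mac1} in general. Machado \cite{Mac2} then showed that near-minimisers of comparable sizes resemble thin neighbourhoods of a subgroup.

This paper concerns a different regime, in which the neighbourhoods have a fixed radius and the dimension grows. Let $G_n$ be $\SO(n)$ or $\SU(n)$, acting on $\F^n$ with $\F=\mathbb{R}$ or $\mathbb{C}$ respectively, and put $N:=\dim_{\mathbb{R}}\F^n$. The neighbourhoods of the stabiliser of a unit vector $u$ are the sets
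$$\mathcal{C}(r):=\{x\in G_n:\re\langle xu,u\rangle>\cos r\}.$$
For $r<\pi/2$ their measure is $(\sin r+o(1))^N$. The triangle inequality on the sphere shows that $\mathcal{C}(r_1)\mathcal{C}(r_2)\mathcal{C}(r_3)\neq G_n$ when $r_1+r_2+r_3\leq\pi$. Our main result says that no other sets do better at exponential scale.

\begin{theorem}\label{thm:main}
Let $r_1,r_2,r_3\in(0,\pi/2)$ with $r_1+r_2+r_3>\pi$. There is $n_0$ such that for all $n\geq n_0$ and all measurable $A_1,A_2,A_3\subset G_n$ with $\mu(A_j)\geq(\sin r_j)^N$, we have
$$A_1A_2A_3=G_n.$$
\end{theorem}

Our motivation is a question about \emph{product-free} sets, that is, sets containing no solution of $xy=z$. Kedlaya \cite{Ked} and Gowers \cite{Gow} asked how large such a subset of $\SU(n)$ can be; see also Eberhard \cite[\S 7]{Ebe}. Gowers' method gives the upper bound $n^{-1/3}$, while his example
\begin{equation}\label{eq:example}
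\{x\in\SU(n):\re\langle xu,u\rangle<-1/2\}
\end{equation}
has measure $(3/4+o(1))^n$. He asked whether an upper bound $c^n$ holds for some $c<1$ \cite[Question 6.4]{Gow}. Ellis, Kindler, Lifshitz and Minzer \cite{EKLM} obtained the bound $\exp(-cn^{1/3})$, which is the best that we have found in the literature. They also showed that the exponent $1/3$ is optimal for the stronger property of product mixing. The analogous extremal problem in large alternating groups was solved by Keevash, Lifshitz and Minzer \cite{KLM}.

If $A$ is product-free, then $AAA^{-1}$ misses the identity. So Theorem \ref{thm:main}, with $r_1=r_2=r_3$ slightly above $\pi/3$, answers Gowers' question and gives the exact rate.

\begin{corollary}\label{cor:free}
The supremum of the measures of measurable product-free subsets of $\SU(n)$ is $(3/4+o(1))^n$.
\end{corollary}

Taking instead $A_3=(G_n\setminus AB)^{-1}$, we obtain a Brunn--Minkowski inequality for sets of unrelated sizes. The sets $\mathcal{C}(r)$ show that it is sharp.

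\begin{corollary}\label{cor:BM}
Let $r_1,r_2\in(0,\pi/2)$ with $r_1+r_2>\pi/2$. If $A,B\subset G_n$ are compact, $\mu(A)\geq(\sin r_1)^N$ and $\mu(B)\geq(\sin r_2)^N$, then
$$\mu(AB)\geq1-\left(\sin(r_1+r_2)+o(1)\right)^N\qquad(n\to\infty).$$
\end{corollary}

We do not determine the subexponential factors, and so we do not show that \eqref{eq:example} is exactly extremal. The range $r_1+r_2<\pi/2$ is not treated. As written, the proof gives no explicit $n_0$.

\subsection{Methods of proof}

Our use of quasi-randomness follows \cite{Mac2}, where two other steps also have counterparts. There, double counting along a subgroup reduces the problem to slices \cite[\S 4.1]{Mac2}. The sets are replaced by density functions at an intermediate scale, where the group looks Euclidean \cite[\S 3.1]{Mac2}. Local quasi-randomness, a notion due to Gowers and Long \cite{GL}, then allows one to return from densities to sets \cite[\S 2.5]{Mac2}. In our setting the Euclidean approximation comes from large dimension rather than small radius, and the limiting objects are Gaussian.

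Call $(A_1,A_2,A_3)$ a \emph{trio} if the $A_j$ are compact of positive measure and $e\notin A_1A_2A_3$. A \emph{frame} is a matrix with $n$ rows and orthonormal columns, and $|\cdot|$ is the Hilbert--Schmidt norm. Let $X$ be uniform on a compact set $A$. We say that $A$ is \emph{$(k,\epsilon)$-spread} if, for every frame $U$ with at most $k$ columns, $X$ can be coupled with a uniformly random frame $V$ so that $\E|XU-V|\leq\epsilon$. The sets $\mathcal{C}(r)$ are far from spread. The first half of the proof shows that every obstruction has this feature, however small its exponential rate.

\begin{theorem}\label{thm:spread}
For every $C\geq1$ there are $k$, $\epsilon>0$ and $n_0$ such that, for $n\geq n_0$, no trio in $G_n$ consists of $(k,\epsilon)$-spread sets of measure at least $e^{-Cn}$.
\end{theorem}

First, we use quasi-randomness to high order. A triple convolution on $G_n$ has a number of derivatives proportional to $n$. So if it vanishes near $e$, it remains exponentially small at $e$ after smoothing (Lemma \ref{lem:flat}). To contradict this, we start from Haar random $x_1,x_2,x_3$ with $x_1x_2x_3=e$ and transport each $x_j$ to $A_j$, letting $x_{j+1}$ absorb the displacement. The points are pairwise independent, and spreadness lets us choose displacements with no preferred direction. A commutator identity shows that these are almost harmless.

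Secondly, we reduce Theorem \ref{thm:main} to Theorem \ref{thm:spread} by repeatedly slicing along $G_{n-1}$. Restrictions of this kind are central to the theory of global functions; see \cite{KLM}. The measures of the slices are governed by Gaussian kernels, and $r_1+r_2+r_3>\pi$ ensures that a certain block matrix is positive definite. If the kernels are non-trivial, this yields a large gain in measure. If they are trivial but some set is not spread, a tilted slice makes that set even less spread, which cannot go on for long. This last step is in the spirit of Eldan's stochastic localisation \cite{Eld}.

\subsection{Outline of the paper}
In \S\ref{sec:prelim} we collect consequences of curvature and of non-abelian Fourier theory. Theorem \ref{thm:spread} is proved in \S\ref{sec:spread}. In \S\ref{sec:reduce} we establish the increment and deduce Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

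\subsection{Notation}
Throughout, $n$ is large, $G=G_n$, and indices $j$ are taken modulo $3$. We write $f\ll g$ or $f=O(g)$ if $|f|$ is at most an absolute constant times $g$; subscripts indicate dependence on parameters. The operator norm is $\|\cdot\|$.

The Lie algebra $\mathfrak{g}$ carries the inner product $\re\tr(\xi^*\zeta)$. The norms $|\cdot|$ and $\|\cdot\|$ on $\mathfrak{g}$ define bi-invariant length metrics $d$ and $d_\infty$ on $G$. They satisfy $d_\infty\leq d$ and $d_\infty(e^\xi,e^\zeta)\leq\|\xi-\zeta\|$. Lipschitz constants refer to $d$ unless stated otherwise. We put $\partial_\xi\phi(x):=\frac{d}{ds}\big|_{s=0}\phi(e^{s\xi}x)=\langle\nabla\phi(x),\xi\rangle$, and write $P_t=e^{t\Delta}$ for the heat semigroup.

For a frame $U$ with $k$ columns, $H_U\cong G_{n-k}$ is its stabiliser and $\mathfrak{h}_U$ is the Lie algebra of $H_U$. For a subspace $F$, the group $H_F$ is its pointwise stabiliser and $\Pi_F$ is the orthogonal projection onto $F$. The unit sphere of $\F^n$ is $\Sph$. The symbol $\Ent$ denotes relative entropy with respect to the invariant probability measure. Finally, for independent Haar random $g_1,g_2,g_3$,
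\begin{equation}\label{eq:T}
\T(\phi_1,\phi_2,\phi_3):=\E\prod_j\phi_j(g_j^{-1}g_{j+1})=\phi_1*\phi_2*\phi_3(e).
\end{equation}

\subsection{Compact Lie groups and curvature}
If $(\xi_a)$ is an orthonormal basis of $\mathfrak{g}$, then
\begin{equation}\label{eq:killing}
\sum_a[\xi_a,[\xi_a,\zeta]]=-\kappa\zeta,
\end{equation}
where $\kappa=n-2$ for $\SO(n)$ and $\kappa=2n$ for $\SU(n)$. So $\kappa\geq n/2$. The Ricci curvature of $G$ is $\kappa/4$, which has the following standard consequences.

\begin{fact}\label{fact:curv}
\begin{enumerate}
\item \cite{BE,OV} Every random element $X$ of $G$ can be coupled with a Haar random $X_0$ so that $\E\,d(X,X_0)^2\ll\Ent(X)/n$.
\item \cite{BE} A $1$-Lipschitz function on $G$ has variance $O(1/n)$.
\item \cite[Thm.~1.1]{Ham} If $0<f\leq M$, then $t|\nabla\log P_tf|^2\leq\log(M/P_tf)$.
\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:fibre}
Let $X$ have density at most $e^{Cn}$ and let $U$ be a frame with at most $n/2$ columns. There is a random $\xi\in\mathfrak{h}_U$ with $\E|\xi|^2\ll C$ such that, given $XU$, the element $Xe^{-\xi}$ is uniform on $XH_U$.
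\end{lemma}

\begin{proof}
By the chain rule, the conditional laws of $X$ on the cosets of $H_U$ have mean entropy at most $Cn$. Apply Fact \ref{fact:curv}(1) in each coset and join the coupled points by a shortest geodesic of the coset.
\end{proof}

The next lemma follows the heat flow argument of Carlen, Lieb and Loss \cite{CLL}.

\begin{lemma}\label{lem:entropy}
Let $X$ have density $f\leq e^{Cn}$, and let $U$ be an independent uniform frame with $k\leq n/2$ columns. Then the law of $(XU,U)$ has entropy $O(Ck)$ with respect to the product of the uniform measures.
\end{lemma}

\begin{proof}
The entropy in question is $\E_U\Ent(f_U)$, where $f_U(x):=\int_{H_U}f(xh)\,dh$. For any density $g$ we have $\Ent(g)=\int_0^\infty I(P_tg)\,dt$, where $I(g):=\int|\nabla g|^2/g$. Moreover $P_t(f_U)=(P_tf)_U$.

In the left-invariant trivialisation, the gradient of $g_U$ lies in $\mathfrak{h}_U^\perp$. By Cauchy--Schwarz, $I(g_U)$ is therefore at most the part of $I(g)$ coming from the directions in $\mathfrak{h}_U^\perp$. As $\mathfrak{g}$ is simple, the projection onto $\mathfrak{h}_U^\perp$ averages over $U$ to the scalar $\dim\mathfrak{h}_U^\perp/\dim\mathfrak{g}\ll k/n$. Hence $\E_U\Ent(f_U)\ll\frac kn\Ent(f)$.
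\end{proof}

\begin{lemma}\label{lem:comm}
For smooth real functions $q,\psi$ on $G$ and $\zeta\in\mathfrak{g}$,
$$\left|\int q\,\partial_\zeta\psi\,d\mu\right|\leq\frac8n\int|\zeta\,\nabla q|\,|\nabla\psi|\,d\mu,$$
where $\zeta\,\nabla q$ is a product of matrices.
\end{lemma}

\begin{proof}
Since $[\partial_\xi,\partial_\zeta]=-\partial_{[\xi,\zeta]}$, identity \eqref{eq:killing} gives $\kappa\partial_\zeta=\sum_a[\partial_{\xi_a},\partial_{[\xi_a,\zeta]}]$. Integrating by parts,
$$\kappa\int q\,\partial_\zeta\psi=\int\Big(\langle\nabla q,[\nabla\psi,\zeta]\rangle-\langle[\nabla q,\zeta],\nabla\psi\rangle\Big)=2\int\langle[\zeta,\nabla q],\nabla\psi\rangle.$$
For skew-Hermitian $\zeta,\xi$ we have $(\xi\zeta)^*=\zeta\xi$, so that $|[\zeta,\xi]|\leq2|\zeta\xi|$.
\end{proof}

\subsection{Non-abelian Fourier theory and quasi-randomness}

\begin{lemma}\label{lem:flat}
For every $C\geq1$ there is $\delta>0$ with the following property. Let $(A_1,A_2,A_3)$ be a trio with $\mu(A_j)\geq e^{-Cn}$, and put $f_j:=\mathbf{1}_{A_j}/\mu(A_j)$ and $t:=\delta/n$. Then
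$$\T(P_tf_1,P_tf_2,P_tf_3)\leq e^{-5n}.$$
\end{lemma}

\begin{proof}
Let $\pi$ be an irreducible representation with highest weight $\nu$ and dimension $d_\pi$. For $\SU(n)$ we normalise $\nu_{\lceil n/2\rceil}=0$. Put $|\nu|:=\sum|\nu_i|$. The eigenvalue $c_\pi$ of $-\Delta$ satisfies $c_\pi\leq|\nu|^2+n|\nu|$. We claim that
\begin{equation}\label{eq:weyl}
d_\pi\geq(1+|\nu|/2n)^{n/5}.
\end{equation}

For $\SU(n)$, Weyl's formula reads $d_\pi=\prod_{i<l}\big(1+\frac{\nu_i-\nu_l}{l-i}\big)$. Either the positive or the negative entries contribute at least half of $|\nu|$. Pairing each of them with the indices in the other half of $\{1,\dots,n\}$ gives $d_\pi\geq(1+|\nu|/2n)^{n/2}$. For $\SO(n)$, every factor in Weyl's formula is at least $1$, and each pair $i<l\leq n/2$ contributes at least
$$1+(|\nu_i|+|\nu_l|)/n\geq(1+|\nu_i|/n)^{1/2}(1+|\nu_l|/n)^{1/2}.$$
So $d_\pi\geq(1+|\nu|/n)^{(\lfloor n/2\rfloor-1)/2}$, and \eqref{eq:weyl} follows.

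With $m:=\lfloor n/20\rfloor$ we deduce that $c_\pi^l\leq(4n^2)^ld_\pi^{1/2}$ for $0\leq l\leq m$. Let $T:=f_1*f_2*f_3$, and denote isotypic components by a subscript $\pi$. The inversion formula gives $\|T_\pi\|_\infty\leq d_\pi^{-1/2}\prod_j\|f_{j,\pi}\|_2$. By Parseval's identity,
$$\sum_\pi c_\pi^l\|T_\pi\|_\infty\leq(4n^2)^l\prod_j\|f_j\|_2\leq(4n^2)^le^{3Cn/2}\qquad(0\leq l\leq m).$$
So the distribution $\Delta^lT$ is a continuous function for $l\leq m$. It vanishes near $e$, because $A_1A_2A_3$ is compact and misses $e$. Thus $\sum_\pi c_\pi^lT_\pi(e)=0$ for $l\leq m$. Taylor's formula now gives
$$\T(P_tf_1,P_tf_2,P_tf_3)=\sum_\pi e^{-3tc_\pi}T_\pi(e)\leq\frac{(12n^2t)^m}{m!}e^{3Cn/2}\leq(700\delta)^me^{3Cn/2}.\qedhere$$
\end{proof}

We also need harmonic analysis on the sphere. The space $L^2(\Sph)$ is the sum of the spaces of harmonic polynomials of a given degree, or of a given bidegree $(p,q)$ when $\F=\mathbb{C}$. These are irreducible and pairwise inequivalent. Those of total degree at least $2$ have dimension $\gg n^2$. A space $\pi$ of total degree $l$ has a zonal function $\omega_\pi$, normalised by $\omega_\pi(1)=1$, and
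\begin{equation}\label{eq:zonal}
|\omega_\pi(\cos\theta)|\leq\E\left(\cos^2\theta+|z|^2\sin^2\theta\right)^{l/2},
\end{equation}
where $z$ is a coordinate of a uniform unit vector of $\F^{n-1}$.

Indeed, $\omega_\pi$ is the average, over the stabiliser of the first basis vector, of any polynomial in $\pi$ that equals $1$ at that vector. In the real case take $(u_1+iu_2)^l$. In the complex case take $u_1^p\bar u_1^q$ if $pq=0$, and otherwise $(u_1+au_2)^p(\bar u_1-a^{-1}\bar u_2)^q$ with $a=\sqrt{q/p}$. Each of these has modulus at most $(|u_1|^2+|u_2|^2)^{l/2}$, the last by the weighted AM--GM inequality.

The following lemma says that a set of exponentially small measure only detects functions of boundedly many coordinates.

\begin{lemma}\label{lem:junta}
For all $C\geq1$ and $\epsilon>0$ there is $k$ such that the following holds for large $n$. Let $X$ have density at most $e^{Cn}$, let $u$ be uniform on $\Sph$ and independent of $X$, and let $\phi,\psi:\Sph\to[-1,1]$ be measurable. Then there are $l\leq k$ and a subspace $F$ of dimension at most $k$ with
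$$|\E\,\psi(Xu)(\phi-\phi')(u)|\leq\epsilon,$$
where $\phi'$ is the orthogonal projection of $\phi$ onto the polynomials of degree at most $l$ in the real coordinates of $\Pi_Fu$.
\end{lemma}

\begin{proof}
Write $\phi=\phi_{\leq l}+\phi_{>l}$ according to total degree.

\emph{High degrees.} For frames $U,V$ with two columns, let $u_\theta:=U(\cos\theta,\sin\theta)^T$, define $v_\theta$ likewise, and put
$$Y:=\frac1{2\pi}\int_0^{2\pi}\psi(v_\theta)\phi_{>l}(u_\theta)\,d\theta.$$
Let $U$ be uniform. Under the law $\PP$ in which $V=XU$, we have $\E Y=\E\,\psi(Xu)\phi_{>l}(u)$ and $\E Y^2\leq1$. Under the law $\mathbb{Q}$ in which $V$ is uniform and independent of $U$,
$$\E_{\mathbb{Q}}Y^2\leq\frac1{2\pi}\int_0^{2\pi}\sup_{\deg\pi>l}|\omega_\pi(\cos\theta)|\,d\theta.$$
By \eqref{eq:zonal}, this tends to $0$ as $l$ and $n$ tend to infinity. By Lemma \ref{lem:entropy}, every event $E$ satisfies $\PP(E)\ll C/\log(1/\mathbb{Q}(E))$. Since $|\E Y|\leq\epsilon/4+\PP(|Y|>\epsilon/4)^{1/2}$, we can fix $l=l(C,\epsilon)$ so that $|\E Y|\leq\epsilon/2$.

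\emph{Low degrees.} Each harmonic space of degree at most $l$ embeds isometrically and equivariantly in a tensor product of at most $l$ copies of $\mathbb{C}^n$ and its conjugate. An element $\xi\in\mathfrak{g}$ acts on a tensor as the sum of its actions on the factors. Cauchy--Schwarz therefore gives
$$\|\xi\cdot\phi_{\leq l}\|_2^2\leq\tr(\xi^*\xi\rho)$$
for a positive semidefinite matrix $\rho$ over $\F$, built from partial traces, with $\tr\rho\leq l^2$. Let $F$ be spanned by the eigenvectors of $\rho$ with eigenvalue larger than $\eta^2$, so that $\dim F\leq l^2/\eta^2$.

The function $\Psi(x):=\E_u\psi(xu)\phi_{\leq l}(u)$ is then $\eta$-Lipschitz along each coset $xH_F$. Its mean on that coset is $\E_u\psi(xu)\phi'(u)$, because $\phi'$ is the $H_F$-average of $\phi_{\leq l}$. Lemma \ref{lem:fibre} gives $|\E\,\psi(Xu)(\phi_{\leq l}-\phi')(u)|\ll\eta\sqrt C$. It remains to choose $\eta$ small.
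\end{proof}

\section{Products of spread sets}\label{sec:spread}

\subsection{Density functions}
Our density functions are heat averages. We first show that a displacement of small operator norm has little effect on $\T$, even if it depends on the point displaced.

\begin{lemma}\label{lem:replace}
Let $\phi_2,\phi_3$ be smooth positive functions whose logarithms are $Ln$-Lipschitz. Let $X,X'$ be random elements of $G$, and let $E$ be an event on which $d_\infty(X,X')\leq\rho$. If $f$ is the density of $X$ and $f'$ is the density of the measure $\PP(E\cap\{X'\in\cdot\})$, then for $t>0$
$$\T(P_tf',\phi_2,\phi_3)\leq e^{8L^2\rho n}\,\T(P_tf,\phi_2,\phi_3).$$
\end{lemma}

\begin{proof}
We have $\T(\phi,\phi_2,\phi_3)=\int\phi\Psi$, where $\Psi(x):=\int\phi_2(x^{-1}y)\phi_3(y^{-1})\,d\mu(y)$. Put $\psi(y):=\phi_2(x^{-1}y)$ and $q(y):=\phi_3(y^{-1})$. Then $\partial_\zeta\Psi(x)=-\int q\,\partial_\zeta\psi$, and Lemma \ref{lem:comm} yields
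$$|\partial_\zeta\Psi(x)|\leq8L^2n\|\zeta\|\,\Psi(x).$$
So $\log\Psi$ is $8L^2n$-Lipschitz for $d_\infty$. The same holds for $\log P_t\Psi$, since $P_t\Psi$ is an average of translates of $\Psi$. Hence $\E\,\mathbf{1}_EP_t\Psi(X')\leq e^{8L^2\rho n}\,\E P_t\Psi(X)$, which is the claim.
\end{proof}

\subsection{Displacements with no preferred direction}

In the next lemma, it is essential that $K$ does not depend on $\eta$.

\begin{lemma}\label{lem:moves}
For all $C\geq1$ and $\rho>0$ there is $K=K(C,\rho)$, and for every $\eta>0$ there are $k$ and $\epsilon>0$, such that the following holds for large $n$. Let $A$ be $(k,\epsilon)$-spread with $\mu(A)\geq e^{-Cn}$. Then there are a set $I$ of at most $e^{Kn}$ labels, all but one of which are called \emph{good}, and vectors $\zeta_i\in\mathfrak{g}$ with $|\zeta_i|^2\ll C$. There is also a coupling of a uniform $X\in A$, a Haar random $X_0$ and a random label $i$ such that:
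\begin{enumerate}
\item the label $i$ is good with probability at least $19/20$, and then $d_\infty(X_0e^{\zeta_i},X)\leq\rho$;
\item $\|\E\,\zeta_i^*\zeta_i\|\leq\eta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be a frame with at most $k$ columns. Take $\xi\in\mathfrak{h}_U$ from Lemma \ref{lem:fibre}, so that $\E|\xi|^2\leq\Lambda$ with $\Lambda\ll C$. Take a uniform frame $V$ with $\E|XU-V|\leq\epsilon$, independent of $(X,\xi)$ given $XU$.

There is $g=g(XU,V)\in G$ with $gXU=V$ and $d(g,e)\ll_k|XU-V|$. Indeed, both frames lie in a subspace of dimension $2k+1$. The manifold of frames in that subspace is homogeneous under $G_{2k+1}$, and its quotient metric is comparable to its Euclidean metric. Now $X_0:=gXe^{-\xi}$ is Haar distributed, and
\begin{equation}\label{eq:coupling}
\E|\xi|^2\leq\Lambda,\qquad\E\,d(X_0e^\xi,X)\ll_k\epsilon.
\end{equation}
The matrix $S_U:=\E\,\xi^*\xi$ has trace at most $\Lambda$ and annihilates $U$.

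Let $m:=\lceil2\Lambda/\eta^2\rceil$. Start from the empty frame $U_1$. Obtain $U_{l+1}$ from $U_l$ by appending the eigenvectors of $S_{U_l}$ with eigenvalue at least $\eta^2/2$. At most $m$ columns are appended each time, so $k:=m^2$ suffices for $m$ steps. We have $S_{U_l}\leq\eta^2/2+\Lambda Q_l$, where the $Q_l$ are mutually orthogonal projections. The uniform mixture of the $m$ couplings therefore satisfies \eqref{eq:coupling} and $\|\E\,\xi^*\xi\|\leq\eta^2$. For $\epsilon$ small enough, the event
$$E:=\{|\xi|^2\leq40\Lambda,\ d(X_0e^\xi,X)\leq\rho/2\}$$
has probability at least $19/20$.

A matrix with $|\xi|^2\leq40\Lambda$ is within $\rho/8$, in operator norm, of a matrix of rank $O(C/\rho^2)$ and no larger Hilbert--Schmidt norm. The latter matrices have a $\rho/8$-net of size $e^{O_{C,\rho}(n)}$. So the ball $\{|\xi|^2\leq40\Lambda\}$ splits into $e^{O_{C,\rho}(n)}$ Borel cells of diameter at most $\rho/2$ in operator norm.

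On $E$, let the label $i$ be the cell containing $\xi$, and put $\zeta_i:=\E[\xi\mid i]$. Off $E$, use the one remaining label, with $\zeta_i:=0$. Then $\|\zeta_i-\xi\|\leq\rho/2$ on $E$, which gives (1). Jensen's inequality gives $\E\,\zeta_i^*\zeta_i\leq\E\,\xi^*\xi$, which gives (2).
\end{proof}

\subsection{Proof of Theorem \ref{thm:spread}}
Let $\delta$ and $t=\delta/n$ be given by Lemma \ref{lem:flat}, and put $\omega:=e^{-5n}$. By Fact \ref{fact:curv}(3), if $0\leq f\leq e^{Kn}$ with $K\geq1$, then
\begin{equation}\label{eq:lip}
|\nabla\log(P_tf+\omega)|^2\leq(7K/\delta)\,n^2.
\end{equation}
Put $K_0:=C$ and define successively, for $j=1,2,3$,
$$\rho_j:=\frac{\delta}{56K_{j-1}},\qquad K_j:=\max\big(K_{j-1},K(C,\rho_j)\big).$$
Finally put $L^2:=7K_3/\delta$ and $\eta:=1/(192L^2)$. Choose $k$ and $\epsilon$ so that Lemma \ref{lem:moves} applies with this $\eta$ and each $\rho_j$. All these constants depend only on $C$.

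Suppose that $(A_1,A_2,A_3)$ is a trio of $(k,\epsilon)$-spread sets of measure at least $e^{-Cn}$, with normalised indicators $f_j$. Apply Lemma \ref{lem:moves} to $A_j$ and $\rho_j$, obtaining a label set $I_j$. For $i\in I_j$, let $p_i(x)$ be the probability of the label $i$ given $X_0=x$, so that $\sum_{i\in I_j}p_i=1$. The law of $X_0e^{\zeta_i}$, restricted to good labels, has density
$$f_j'(x):=\sum_{i\in I_j\text{ good}}p_i(xe^{-\zeta_i})\leq e^{K_jn}.$$
Put $\phi_j:=P_tf_j+\omega$ and $\phi_j':=P_tf_j'+\omega$. We estimate $\T(\phi_1',\phi_2',\phi_3')$ in two ways.

\emph{Upper bound.} Lemma \ref{lem:flat} gives $\T(\phi_1,\phi_2,\phi_3)\leq8\omega$. Replace $\phi_j$ by $\phi_j'$ for $j=1,2,3$ in turn, using the cyclic symmetry of $\T$. At step $j$, the other two functions satisfy \eqref{eq:lip} with $K=K_{j-1}$. By Lemma \ref{lem:replace} and the choice of $\rho_j$, each step costs a factor of at most $e^n$. Hence
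\begin{equation}\label{eq:upper}
\T(\phi_1',\phi_2',\phi_3')\leq8e^{-2n}.
\end{equation}

\emph{Lower bound.} For $i\in I_j$ put $q_i:=(1-\omega)P_tp_i+\omega/|I_j|$. These functions sum to $1$ over $I_j$, and $\log q_i$ is $Ln$-Lipschitz by Fact \ref{fact:curv}(3). Since $P_t$ commutes with translations, $\phi_j'(x)\geq\sum_{i\text{ good}}q_i(xe^{-\zeta_i})$. Insert this in \eqref{eq:T}. In the term with labels $(i_1,i_2,i_3)$, substitute $g_{j+1}e^{\zeta_{i_j}}$ for $g_{j+1}$. With $x_j:=g_j^{-1}g_{j+1}$, we obtain
$$\T(\phi_1',\phi_2',\phi_3')\geq\sum_{i_1,i_2,i_3\text{ good}}\E\prod_jq_{i_j}\big(e^{-\zeta_{i_{j-1}}}x_j\big).$$
Now, given $(x_1,x_2,x_3)$, draw the labels independently, with $i_j=i$ having probability $q_i(x_j)$. The inequality becomes
\begin{equation}\label{eq:ratio}
\T(\phi_1',\phi_2',\phi_3')\geq\E\big[\mathbf{1}_{\text{all labels good}}\,Y_1Y_2Y_3\big],\qquad Y_j:=\frac{q_{i_j}(e^{-\zeta_{i_{j-1}}}x_j)}{q_{i_j}(x_j)}.
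\end{equation}

The $x_j$ are Haar distributed and pairwise independent. So $\zeta:=\zeta_{i_{j-1}}$ is independent of $(x_j,i_j)$. Each label has the law given by Lemma \ref{lem:moves}, up to a mixture with weight $\omega$. Hence all three are good with probability at least $3/4$, and $\|\E\,\zeta^*\zeta\|\leq4\eta^2$. In particular $\E|\zeta\xi|\leq2\eta|\xi|$ for every fixed matrix $\xi$.

Put $\psi_{i,s}(x):=\log q_i(e^{-s\zeta}x)$, which is $Ln$-Lipschitz. By Lemma \ref{lem:comm},
\begin{align*}
-\E\log Y_j&=\E_\zeta\sum_{i\in I_j}\int_0^1\int q_i\,\partial_\zeta\psi_{i,s}\,d\mu\,ds\\
&\leq8L\sum_{i\in I_j}\int\E_\zeta|\zeta\,\nabla q_i|\,d\mu\leq16\eta L^2n=\frac n{12}.
\end{align*}
Also $\E Y_j=1$, so the negative part of $\log Y_j$ has mean at most $n/12+1$. By Markov's inequality, $Y_1Y_2Y_3\geq e^{-n-12}$ with probability at least $3/4$. So \eqref{eq:ratio} is at least $\frac12e^{-n-12}$. For large $n$ this contradicts \eqref{eq:upper}. \qed

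\section{Reducing to spread sets}\label{sec:reduce}

\subsection{Double counting and a potential}
For $u\in\Sph$, choose $g_u\in G$ sending the last basis vector to $u$. The \emph{slices} of a compact set $A$ are
$$A_{v,u}:=\{h\in G_{n-1}:g_vhg_u^{-1}\in A\}.$$
Let $X$ be uniform on $A$ and let $u$ be an independent uniform vector. By double counting,
$$R_A(v,u):=\mu(A_{v,u})/\mu(A)$$
is the density of $(Xu,u)$ on $\Sph^2$. If $(A_j)_j$ is a trio and $u_1,u_2,u_3\in\Sph$, then the slices $(A_j)_{u_j,u_{j+1}}$ form a trio in $G_{n-1}$, provided that they have positive measure.

Fix $k$. We measure the failure of spreadness by
$$\D(A):=\max_U\int\dist(xU,AU)\,d\mu(x)\in[0,2].$$
Here $U$ ranges over all $n\times k$ matrices with $|U|=1$, and the distance is the Hilbert--Schmidt one.

\begin{lemma}\label{lem:bonus}
For every non-empty compact $A$ there are an $n\times k$ matrix $U$ with $|U|=1$, and an $n\times n$ matrix $Z$ of rank at most $k$ with $|Z|\ll1$, such that whenever $A_{v,u}\neq\emptyset$,
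$$N\D(A_{v,u})\geq N\D(A)+N\re\langle Zu,v\rangle+\tfrac12N\D(A)|U^*u|^2-\mathcal{E}(v,u),$$
where $\mathcal{E}$ has norm $O(n^{-1/2})$ in $L^1(\Sph^2)$.
\end{lemma}

\begin{proof}
Let $U$ attain the maximum. Put $\psi(x):=\dist(xU,AU)$ and $\bar\psi(v,u):=\int\psi(g_vhg_u^{-1})\,dh$. Let $U'$ consist of the first $n-1$ rows of $g_u^{-1}U$. Then $|U'|^2=1-|U^*u|^2$, and $\dist(hU',A_{v,u}U')\geq\psi(g_vhg_u^{-1})$. Rescaling $U'$, we find
\begin{equation}\label{eq:rescale}
\D(A_{v,u})\geq\bar\psi(v,u)\left(1+\tfrac12|U^*u|^2\right).
\end{equation}

The function $\bar\psi$ is the kernel of the operator $\phi\mapsto\int\psi(x)\phi(x^{-1}\cdot)\,d\mu(x)$ on $L^2(\Sph)$. On a harmonic space $\pi$, this operator is $\hat\psi(\pi):=\int\psi(x)\pi(x)\,d\mu(x)$. As $\psi$ is $1$-Lipschitz, Parseval's identity and Fact \ref{fact:curv}(2) give $\sum_{\pi\neq1}d_\pi|\hat\psi(\pi)|^2\ll1/n$. So the degrees at least $2$ contribute $O(n^{-3/2})$ to $\bar\psi$ in $L^2(\Sph^2)$.

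Degree $0$ contributes $\D(A)$. Degree $1$ contributes $\re\langle Zu,v\rangle$, where $Z:=N\int\psi(x)x\,d\mu(x)$, and the same Parseval bound gives $|Z|\ll1$. Since $\psi$ is right-invariant under the stabiliser of $U$, the matrix $Z$ vanishes on the orthogonal complement of the columns of $U$. Finally, $\|\bar\psi-\D(A)\|_2\ll1/n$ and $N|U^*u|^2$ is bounded in $L^2$. Substituting in \eqref{eq:rescale} concludes the proof.
\end{proof}

Put $r(A):=\arcsin\big(\mu(A)^{1/N}\big)$. Given positive $\lambda_1,\lambda_2,\lambda_3$ and $\theta$, the \emph{potential} of a trio in $G_n$ is
$$\Phi:=\sum_j\lambda_j\log\mu(A_j)+\theta N\sum_j\D(A_j).$$
Here $N$ always refers to the group in which the trio lies. The main result of this section is the following increment.

\begin{proposition}\label{prop:step}
Given $k$ and positive $\lambda_1,\lambda_2,\lambda_3,\eta_0,\epsilon$, there is $\theta_0\in(0,1]$ such that the following holds for all $0<\theta\leq\theta_0$, all $L>0$ and all sufficiently large $n$. If a trio in $G_n$ satisfies
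$$\sum_jr(A_j)\geq\pi+\eta_0\qquad\text{and}\qquad\max_j\D(A_j)\geq\epsilon,$$
then some trio of its slices has potential at least $\Phi+L$.
\end{proposition}

\subsection{A lemma on quadratic forms}
Let $\mathcal{H}$ be a separable real Hilbert space. We identify bounded quadratic forms with symmetric operators. For a Hilbert--Schmidt operator $M$ on $\mathcal{H}$ with $\|M\|<1$, put
$$K_M:=\begin{pmatrix}1&M\\M^T&1\end{pmatrix},\qquad q_M:=K_M^{-1}-1.$$
The diagonal blocks of $q_M$ are $(1-MM^T)^{-1}-1$ and $(1-M^TM)^{-1}-1$, which are of trace class. Its upper right block is $-(1-MM^T)^{-1}M$.

\begin{lemma}\label{lem:forms}
Given positive $\lambda_1,\lambda_2,\lambda_3,\eta_0,B,c$, the following holds for all sufficiently small $\theta>0$. Let $M_j$ be Hilbert--Schmidt with $\|M_j\|\leq\cos r_j$, where $r_j\in(0,\pi/2]$ and $\sum r_j\geq\pi+\eta_0$. Let $b$ be a quadratic form on $\mathcal{H}^3$ of trace norm at most $B$. Suppose that $b(s)\geq c$ for some unit vector $s$ lying in one of the three summands. Then the form
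$$s\mapsto\sum_j\lambda_jq_{M_j}(s_j,s_{j+1})-2\theta b(s)$$
takes a negative value.
\end{lemma}

\begin{proof}
Implied constants may depend on the $\lambda_j$, $\eta_0$ and $B$. Note that $r_j\geq\eta_0$. Let $\mathbf{K}$ be the symmetric operator on $\mathcal{H}^3$ with identity blocks on the diagonal and $M_j$ in position $(j,j+1)$. With $c_j:=\cos r_j$,
$$\langle\mathbf{K}s,s\rangle\geq\sum_j|s_j|^2-2\sum_jc_j|s_j||s_{j+1}|.$$
The scalar form on the right has determinant $\sin^2r_1\sin^2r_2-(c_3+c_1c_2)^2$. This is positive because $c_3<-\cos(r_1+r_2)$. The smaller principal minors are positive too. By compactness, $\mathbf{K}\geq\kappa_0$ for some $\kappa_0=\kappa_0(\eta_0)>0$.

Let $Q:=\sum_j\lambda_jq_{M_j}(s_j,s_{j+1})$. The restriction of $\mathbf{K}$ to the summands $j$ and $j+1$ is $K_{M_j}$, and $q_MK_M=1-K_M$ has zero diagonal blocks. So all diagonal blocks of $Q\mathbf{K}$ vanish.

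Suppose that $Q':=Q-2\theta b$ is positive semidefinite. Its diagonal blocks are of trace class, hence so is $Q'$. Therefore
$$\kappa_0\|Q'\|\leq\tr(Q'\mathbf{K})=-2\theta\tr(b\mathbf{K})\ll\theta.$$
Thus $\|Q\|\ll\theta$. The off-diagonal blocks of $Q$ then show that $\|M_j\|\ll\theta$. In turn, the diagonal blocks of $Q$ have norm $O(\theta^2)$. At the given vector $s$ we get $Q'(s)\leq O(\theta^2)-2\theta c$, which is negative for small $\theta$. This is a contradiction.
\end{proof}

\subsection{The Gaussian limit}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Choose $\theta_0\leq1$ from Lemma \ref{lem:forms}, with $c=\epsilon/2k$ and with $B$ a large absolute multiple of $k$. Suppose that for some $\theta\leq\theta_0$ and some $L$ there are counterexamples with $n\to\infty$. They satisfy $\mu(A_j)\geq e^{-Cn}$ with $C=C(\eta_0)$. Fix a non-principal ultrafilter, take all limits in $n$ along it, and put $r_j:=\lim r(A_j)$.

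We work in the Loeb probability spaces on the ultraproducts of $\Sph$, $\Sph^2$, $\Sph^3$ and $A_j$; see \cite{Cut}. We use three standard properties. Limits of uniformly integrable sequences of functions commute with integration. Every bounded measurable function is almost everywhere the limit of a uniformly bounded sequence. Fubini's theorem holds. Let $\mathcal{L}$ be the Loeb $\sigma$-algebra of $\Sph$. That of $\Sph^2$ is larger than $\mathcal{L}\otimes\mathcal{L}$.

\emph{Step 1: the limiting kernels.} By Lemma \ref{lem:entropy}, the sequences $R_{A_j}$ are uniformly integrable. Let $R_j$ be their limits, and put
$$W_j:=\E[R_j\mid\mathcal{L}\otimes\mathcal{L}].$$
Let $\mathcal{F}\subset\mathcal{L}$ be generated by the Gaussian variables $\lim\sqrt N\re\langle u,w\rangle$, where $w$ ranges over sequences of unit vectors. We claim that $W_j$ is $\mathcal{F}\otimes\mathcal{F}$-measurable.

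Let $\phi,\psi$ be bounded and $\mathcal{L}$-measurable, with $\E[\phi\mid\mathcal{F}]=0$. Apply Lemma \ref{lem:junta} to sequences representing them. The moments of $\sqrt N\Pi_Fu$ converge to Gaussian moments, and $\phi$ is orthogonal to all polynomials in the limit. So the projections $\phi'$ tend to $0$ in $L^2$. As the accuracy in Lemma \ref{lem:junta} is arbitrary, $\int W_j(v,u)\psi(v)\phi(u)=0$. The same argument for $A_j^{-1}$ exchanges the two variables, and the claim follows.

Let $U_j,Z_j$ be given by Lemma \ref{lem:bonus}. The functions $W_j$ depend on only countably many Gaussian variables. By Gram--Schmidt, there are sequences of orthonormal vectors $e_1,e_2,\dots$ such that each $W_j(v,u)$ is a function of $(\hat v,\hat u)$, where
$$\hat u:=\big(\lim\sqrt N\langle u,e_a\rangle\big)_{a\geq1}.$$
We may assume that the first $9k$ vectors span a space containing the ranges of all the $U_j$, $Z_j$ and $Z_j^*$. Let $\mathcal{H}$ be $\ell^2(\F)$, viewed as a real Hilbert space. The real coordinates of $\hat u$ are independent standard Gaussians. The matrices $U_j,Z_j$ have limits with finitely many non-zero entries, which we denote by the same letters. Put
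$$b_j(a,a'):=\re\langle Z_ja',a\rangle+\tfrac12\lim\D(A_j)\,|U_j^*a'|^2,\qquad b(s):=\sum_jb_j(s_j,s_{j+1}).$$
The form $b$ has trace norm $O(k)$. For some $j$ we have $\lim\D(A_j)\geq\epsilon$. Placing the top singular vector of $U_j$ in the summand $j+1$ gives a unit vector $s$ with $b(s)\geq\epsilon/2k$.

\emph{Step 2: the kernels are Gaussian mixtures.} For $X$ uniform on $A_j$, let $M$ be the random infinite matrix with entries $\lim\langle Xe_{a'},e_a\rangle$, and let $M^{(m)}$ be its $m\times m$ corner. Taking a corner is a $1$-Lipschitz map, and the corner of a Haar random element tends to $0$. So Fact \ref{fact:curv}(1) gives $\E|M^{(m)}|^2\ll C$, uniformly in $m$. Hence $M$ is almost surely Hilbert--Schmidt.

For unit vectors $w,w'$ and $0<r<\pi/2$, the set $\{x:\re\langle xw,w'\rangle\geq\cos r\}$ has measure at most $(\sin r)^{N-1}$. For $r<r_j$, this is negligible compared with $\mu(A_j)$. It follows that $\|M\|\leq\cos r_j$ almost surely.

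Given $X$, the first $m$ coordinates of $\sqrt N(Xu,u)$ are asymptotically Gaussian with covariance $K_{M^{(m)}}$. So the conditional expectation of $W_j$ given the first $m$ coordinates of $\hat v$ and $\hat u$ is
\begin{equation}\label{eq:mixture}
W_j^{(m)}=\E_M\left[\big(\det K_{M^{(m)}}\big)^{-1/2}\exp\left(-\tfrac12q_{M^{(m)}}(\hat v,\hat u)\right)\right].
\end{equation}
By martingale convergence, $W_j^{(m)}\to W_j$ almost everywhere.

\emph{Step 3: tilting.} For each $j$, pick $M_j$ in the support of the law of $M$ in the separable space of Hilbert--Schmidt operators. Then $\|M_j\|\leq\cos r_j$. By Lemma \ref{lem:forms} and continuity, there is a finitely supported $s\in\mathcal{H}^3$ with
$$\gamma:=2\theta b(s)-\sum_j\lambda_jq_{M_j}(s_j,s_{j+1})>0.$$
For $S>0$, let $\chi$ be the probability measure on the ultraproduct of $\Sph^3$ with density
$$\prod_j\exp\big(\sqrt S\langle s_j,\hat u_j\rangle-S|s_j|^2/2\big).$$
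Under $\chi$ the $\hat u_j$ remain independent, and $\hat u_j$ is shifted by $\sqrt Ss_j$. In particular $\E_\chi b_j(\hat u_j,\hat u_{j+1})\geq Sb_j(s_j,s_{j+1})$.

Let $0<\eta<1$. The event $|M-M_j|\leq\eta$ has positive probability. Restrict \eqref{eq:mixture} to this event and apply Jensen's inequality. On it we have $\det K_{M^{(m)}}\leq1$, the trace of $q_{M^{(m)}}$ is bounded uniformly in $m$, and $\|q_{M^{(m)}}-q_{M_j}\|\ll_{\eta_0}\eta$ for large $m$. So for large $m$,
$$\E_\chi\log W_j^{(m)}(u_j,u_{j+1})\geq-\frac S2\Big(q_{M_j}(s_j,s_{j+1})+O_{\eta_0,s}(\eta)\Big)-C_\eta,$$
where $C_\eta$ depends on neither $m$ nor $S$. The positive parts of the $\log W_j^{(m)}$ are bounded in $L^2(\chi)$, since $\int W_j^{(m)}=1$ and $\chi$ has a square-integrable density. By Fatou's lemma, the same lower bound holds for $W_j$. Choosing first $\eta$ small in terms of $\gamma$, and then $S$ large, we obtain
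$$\E_\chi\sum_j\Big(\lambda_j\log W_j(u_j,u_{j+1})+\theta b_j(\hat u_j,\hat u_{j+1})\Big)>L+13.$$
Hence there are rationals $\tau_j$ with $\sum\tau_j>L+13$ such that a set of triples of positive measure satisfies
\begin{equation}\label{eq:good}
W_j(u_j,u_{j+1})>h_j(u_j,u_{j+1})\quad(j=1,2,3),\qquad h_j:=e^{(\tau_j-\theta b_j)/\lambda_j}.
\end{equation}

\emph{Step 4: counting triangles.} We return from $W_j$ to $R_j$ by the counting argument of Elek and Szegedy \cite{ES}. Put $E_j:=\{R_j>h_j\}$ and $w_j:=\E[\mathbf{1}_{E_j}\mid\mathcal{L}\otimes\mathcal{L}]$. Almost everywhere on $\{w_j=0\}$ we have $R_j\leq h_j$, and therefore $W_j\leq h_j$. So $w_j>0$ almost everywhere on $\{W_j>h_j\}$.

For fixed $u_3$, the product $\mathbf{1}_{E_2}(u_2,u_3)\mathbf{1}_{E_3}(u_3,u_1)$ is an $\mathcal{L}\otimes\mathcal{L}$-measurable function of $(u_1,u_2)$. By Fubini's theorem, we may replace $\mathbf{1}_{E_1}$ by $w_1$ in the integral below, and then do the same for $j=2,3$. With \eqref{eq:good}, this gives
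$$\int\prod_j\mathbf{1}_{E_j}(u_j,u_{j+1})=\int\prod_jw_j(u_j,u_{j+1})>0.$$
So $\sum_j(\lambda_j\log R_j+\theta b_j)>L+13$ on a set of triples of positive measure.

The errors $\mathcal{E}$ in Lemma \ref{lem:bonus} have limit $0$ almost everywhere. Replacing $N$ by its value for $G_{n-1}$ lowers the potential by at most $12$. So, for a set of $n$ in the ultrafilter, some trio of slices has potential at least $\Phi+L$. This contradicts the choice of the counterexamples.
\end{proof}

\subsection{Concluding the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $g\notin A_1A_2A_3$. Replace $A_3$ by $A_3g^{-1}$, pass to compact subsets and decrease the $r_j$ slightly. We obtain a trio with $\mu(A_j)\geq(\sin r_j)^N$. Write $\sum r_j=\pi+2\eta_0$, and put
$$\lambda_j:=\tan r_j,\qquad\ell:=\sum_j\lambda_j\log(1/\sin r_j).$$
Call a trio, in a group $G_n$ of any rank, \emph{admissible} if $\sum_j\lambda_j\log(1/\mu(A_j))\leq(\ell+\eta_0)N$.

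The function $y\mapsto\arcsin e^{-y}$ is convex, with derivative $-\lambda_j$ at $\log(1/\sin r_j)$. So admissible trios satisfy $\sum r(A_j)\geq\pi+\eta_0$. In particular $r(A_j)\geq\eta_0$, and $\mu(A_j)\geq e^{-Cn}$ with $C=C(\eta_0)\geq1$. Let $k$ and $\epsilon_1$ be given by Theorem \ref{thm:spread} for this $C$, and put $\epsilon:=\epsilon_1/(4\sqrt k)$. Let $\theta_0$ be given by Proposition \ref{prop:step}, and put $\theta:=\min(\theta_0,\eta_0/12)$. Let $L$ be a large constant.

We allow two operations on a trio: passing to a trio of slices, and replacing one set by a compact subset of positive measure. Perform operations for as long as one of them increases the potential by at least $L$. Let $N_0$ be the initial value of $N$. The potential is initially at least $-\ell N_0$ and never exceeds $6N_0$. So there are at most $(\ell+6)N_0/L$ operations.

If $L$ is large enough, it follows that $N\geq N_0/2$ and $\ell N_0\leq(\ell+\eta_0/2)N$ throughout. Since $\Phi\geq-\ell N_0$, the final trio satisfies
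$$\sum_j\lambda_j\log(1/\mu(A_j))\leq\ell N_0+6\theta N\leq(\ell+\eta_0)N.$$
So it is admissible. We claim that its sets are $(k,\epsilon_1)$-spread when $N_0$ is large.

Let $A$ be one of them. No slicing gains $L$, so $\D(A)<\epsilon$ by Proposition \ref{prop:step}. No subset gains $L$ either, so every compact $A'\subset A$ with $\mu(A')\geq\epsilon\mu(A)$ satisfies
\begin{equation}\label{eq:subsets}
\D(A')\leq\D(A)+\frac{L+\max_j\lambda_j\log(1/\epsilon)}{\theta N}\leq2\epsilon.
\end{equation}
Let $U$ be an $n\times k$ matrix with $|U|=1$, let $X$ be uniform on $A$, and let $X_0$ be Haar random. Let $w$ be the $1$-Wasserstein distance between the laws of $XU$ and $X_0U$. By Kantorovich duality, there is a function $\psi$, $1$-Lipschitz for $|\cdot|$, with $\E\psi(X_0U)=0$ and $\E\psi(XU)=-w$. Since $|\psi|\leq2$ on the orbit of $U$, the set
$$A':=\{x\in A:\psi(xU)\leq-w/2\}$$
has measure at least $\frac w4\mu(A)$. Also $\dist(xU,A'U)\geq\psi(xU)+w/2$, so that $\D(A')\geq w/2$. By \eqref{eq:subsets}, we must have $w\leq4\epsilon$.

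Apply this to a frame with at most $k$ columns, padded with zero columns and normalised. We find that $A$ is $(k,4\sqrt k\,\epsilon)$-spread, as claimed. The final trio therefore contradicts Theorem \ref{thm:spread}.
\end{proof}

\end{document}
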